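\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\pa=\partial \let\na=\nabla \let\om=\omega \let\Om=\Omega \let\al=\alpha
\let\ka=\kappa \let\la=\lambda \let\ep=\varepsilon \let\de=\delta \let\ov=\overline
\let\ls=\lesssim \let\wt=\widetilde \let\wh=\widehat
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\def\bu{\mathbf u}\def\bq{\mathbf q}\def\bU{\mathbf U}\def\bF{\mathbf F}
\def\bR{\mathbf r}\def\bv{\mathbf v}\def\ba{\mathbf a}
\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cD{\mathcal D}\def\cL{\mathcal L}\def\cG{\mathcal G}
\def\sG{\mathsf G}\def\sH{\mathsf H}\def\sg{\mathsf g}\def\sA{\mathsf A}\def\sB{\mathsf B}
\def\fm{\mathfrak m}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
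\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Travelling waves near the Hagen--Poiseuille flow]{Travelling waves near the Hagen--Poiseuille flow at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 3D incompressible Navier--Stokes equations in a circular pipe with a no-slip wall, driven by a constant pressure gradient and periodic along the axis. We prove that, for every period and every sufficiently small viscosity $\nu$, there are smooth three-dimensional travelling waves at distance $O(\nu^{1/2})$ in $L^\infty$, and $O(\nu^{1/6})$ in $C^1$, from the Hagen--Poiseuille flow. In particular, laminar pipe flow is not globally stable at high Reynolds number, although it is linearly stable.
\end{abstract}

\section{Introduction}
This paper concerns the 3D incompressible Navier--Stokes equations in the pipe $(\mathbb R/\ell\mathbb Z)\times\{|X'|<1\}$, with coordinates $X=(X_1,X')$:
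\begin{equation}\label{NS}
\left\{\begin{array}{l}
\pa_t\mathcal U+\mathcal U\cdot\na\mathcal U+\na P-\nu\Delta\mathcal U=4\nu e_1,\\
\na\cdot\mathcal U=0,\qquad \mathcal U|_{|X'|=1}=0.
\end{array}\right.
\end{equation}
The pressure $P$ is periodic, and $4\nu e_1$ is the imposed pressure gradient. The Hagen--Poiseuille flow $\mathcal U_*=(1-|X'|^2)e_1$ is a steady solution. The perturbation $\mathcal V=\mathcal U-\mathcal U_*$ satisfies
\[
\pa_t\mathcal V+\mathcal U_*\cdot\na\mathcal V+\mathcal V\cdot\na\mathcal U_*-\nu\Delta\mathcal V+\na P=-\mathcal V\cdot\na\mathcal V .
\]
Chen, Wei and Zhang \cite{CWZ1} proved that the linearized equation is stable for small $\nu$. Nevertheless, it has been known since Reynolds \cite{Re} that the flow does not stay laminar in experiments. This raises two questions.

1. {\it Is there a perturbation, of any size, which does not decay?}

2. {\it Given a norm, how small can such a perturbation be as $\nu\to0$?}

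For the 2D Couette flow, Masmoudi and Zhao \cite{MZ} proved enhanced dissipation for vorticity perturbations of size $c\nu^{1/2}$ in $H^{log}_xL^2_y$. The size $\nu^{1/2}$ is the $L^2$ norm of a vorticity defect of height and width $\nu^{1/3}$. Slightly larger defects are unstable for some time \cite{LMZ}, but in two dimensions nothing maintains them against viscosity.

For the 3D Couette flow, perturbations of size $c\nu$ in $H^2$ are stable \cite{WZ,CWZ2}; see also \cite{BGM}. The corresponding problem for the pipe is listed as open in \cite{CWZ2}. For rigidity of steady flows in a pipe, see \cite{SWX}.

For Question 1, the evidence has been numerical or formal. Following Nagata's computation in the plane Couette flow \cite{Na}, travelling waves in the pipe were computed in \cite{FE,WK}. They are explained by the self-sustaining process \cite{Wa} and by vortex--wave interaction \cite{HS}. Asymptotic and numerical studies at high Reynolds number include \cite{SB,OTHO,De}. To our knowledge, the existence of such a wave in the pipe has not been proved.

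We answer Question 1 and give an upper bound in Question 2. The main result is the following.

\begin{theorem}\label{main}
For every $\ell>0$ there are $\nu_0,C>0$ such that, for all $0<\nu<\nu_0$, the system \eqref{NS} has a smooth travelling wave $\mathcal U=\mathcal U(X_1-ct,X')$ which is neither axisymmetric nor independent of $X_1$, and which satisfies
\[
\|\mathcal U-\mathcal U_*\|_{L^\infty}\le C\nu^{\frac12},\qquad
\|\na(\mathcal U-\mathcal U_*)\|_{L^\infty}\le C\nu^{\frac16},\qquad 0<1-c\le C|\ln\nu|^{-6}.
\]
There are at least $C^{-1}\nu^{-1/3}|\ln\nu|^{-3}$ such waves that are distinct modulo the symmetries of the pipe.
\end{theorem}

Taking these waves as initial data gives:

\begin{corollary}
For $\nu<\nu_0$ the Hagen--Poiseuille flow is not globally asymptotically stable. Its basin of attraction contains neither the ball of radius $2C\nu^{1/2}$ in $L^\infty$ nor the ball of radius $3C\nu^{1/6}$ in $C^1$.
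\end{corollary}

We now describe the idea of the proof. The waves are concentrated in a thin layer around a cylinder $|X'|=r_c$. There the flow is nearly Couette, and two known instabilities can feed each other. An axisymmetric wave amplifies a \emph{streak}, that is, a modulation of the axial velocity with profile $f(y)$ across the layer and azimuthal wavenumber $m$ \cite{Cr,PW}. The streak leaves a defect $-\mathsf h$, $\mathsf h=\frac12(f'^2+f^2)$, in the averaged vorticity, and a defect can make a long axisymmetric wave neutral \cite{Gi,LK}. Up to logarithms, this is the critical defect of \cite{MZ}, now maintained by the third dimension.

For large $m$ a weak streak is enough, so the loop can be closed perturbatively. Two conditions are needed:
\[
\mathrm{p.v.}\!\int \frac{\mathsf h'}{y}\,dy>0,\qquad \mathsf h'(0)=0 .
\]
In a plane layer the second would follow from symmetry. In a pipe, curvature breaks the symmetry and $\mathsf h'(0)$ has size $1/m$. This is the main difficulty. We balance it by an artificial force of amplitude $\sigma$, and compute $\sigma$ to order $1/m$. For a suitable streak, $\sigma$ changes sign as $r_c$ varies, so it vanishes for some $r_c$.

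The high axial frequencies are controlled by Fourier weights which increase in the direction from which the shear transports, in the spirit of \cite{BGM}, and by a ghost weight \cite{Al}. The layer is attached to the rest of the pipe by inner--outer gluing, as in \cite{DPMW}.

\begin{remark}
The theorem does not determine the transition threshold, and we do not study the stability of the waves. The proof needs a few inequalities for one explicit second order ODE. They are reduced in the appendix to finite arithmetic with stated error bounds.
\end{remark}

\section{Linear estimates and the neutral streak}
For functions on $\mathbb T\times\mathbb R\times\mathbb T$ we write
\[
g=\sum_{j=(k,l)}e^{i(kx+lz)}\int\wh g_j(\eta)e^{i\eta y}d\eta,\qquad t=\sgn k\cdot\mathrm{Re}\,\eta\quad(\sgn0=1),
\]
and $\br t=1+|t|$, $t_\pm=\max(\pm t,0)$. The mean in $(x,z)$ is $\ov g$, the mean in $z$ is $[g]$, and $g_{\ne}=g-\ov g$.

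Let $0\le\theta\le\frac14$. In all norms, $\int$ denotes the sum of the integrals over the two lines $\mathrm{Im}\,\eta=\pm\theta$. The space $W^s$ has norm $\|g\|_s=\int\br t^s|\wh g|$. Thus $|g|\ls e^{-\theta|y|}\|g\|_0$. Multiplication by $y$ is bounded if $\theta$ is lowered, and in a product only one factor needs $\theta>0$.

The linear operator in the layer is $A=iky-\mu(\pa_y^2-\Lambda_0^2)$, where $0<\mu\le1$, $\Lambda_0^2=\la^2k^2+l^2$ and $0\le\la\le1$. The first lemma is a steady form of enhanced dissipation.

\begin{lemma}\label{scalar}
Let $k\ne0$, $D=(|k|/\mu)^{1/3}$ and $g=A^{-1}F$. Let $M>0$ be nondecreasing and Lipschitz, and let the weight $e>0$ satisfy
\begin{equation}\label{adm}
e(t)\le C_0\big(1+(t'-t)/D\big)e(t')\qquad\text{for }t\le t'.
\end{equation}
Then, with an absolute implicit constant,
\[
|k|\sup eM|\wh g|+\int e\Big(|k|M'+\mu M(D+\Lambda_0+|t|)^2\Big)|\wh g|\ls C_0\int eM|\wh F| .
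\]
\end{lemma}

Next, for $l\neq0$ let $\bq=S\bF$ solve
\begin{equation}\label{plane}
A\bq+q_2e_1+(i\la^2k\pi,\pi',il\pi)=\bF,\qquad ikq_1+q_2'+ilq_3=0 .
\end{equation}
For $j\ne0$ put $\Lambda=\max(1,\Lambda_0)$, $\rho=\br k/\Lambda$, $\tau=(\la+\br k^{-1})^{1/2}$, and
\[
\fm_j=1+\frac{t_+}{\Lambda}+\frac{t_-}{\Lambda+|k|^{1/3}},\qquad d=(|k|^{1/3}+\Lambda+|t|)^2 .
\]
For a vector $\bF$, and for a scalar $G$ with $l=0$, define
\[
|\bF|_j=\rho|F_1|+|F_2|+|F_3|,\qquad \|\bF\|_j=\int\fm_j|\wh\bF|_j,\qquad
\|G\|_j=\tau\rho\int\frac{\fm_j|\wh G|}{\Lambda+|t|}.
\]

\begin{lemma}\label{system}
With constants depending only on $\mu$,
\[
\|d\,\bq\|_j\ls\|\bF\|_j,\qquad \|(0,\pi',l\pi)\|_j\ls(1+\br k^{1/3}/\Lambda)\|\bF\|_j .
\]
If $l=0$ and $\om=A^{-1}G$, then $\|d\,\om\|_j\ls\|G\|_j$. If moreover $\la|k|\ls1$, then $\|\om\|_{-2}\ls|k|^{-3/2}\|G\|_j$. For $k\ne0$, a weight $M$ can be inserted in the bounds for $d\,\bq$ and $d\,\om$ as in Lemma \ref{scalar}, with constants independent of $M$.
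\end{lemma}

The last lemma provides the streak. Let $R_\pm$ be multiplication by $1/(y\mp i0)$, that is, $\wh{R_\pm F}(\eta)=i\int_\eta^{\pm\infty}\wh F$. Put $J=1+2\ka y$ and $\Delta_\ka=\pa_yJ\pa_y-J^{-1}$. For $a\in\mathbb R$ consider the system
\begin{equation}\label{streak}
\begin{gathered}
y\sG_\pm=Jf''+(1+2\ka(a-1)y)f,\qquad \Delta_\ka v_\pm=\sG_\pm+2\ka\sH_\pm,\qquad y\sH_\pm=f'+v_\pm,\\
(-\Delta_\ka)^3f=\frac s2\sum_\pm\Big(J\sH_\pm''+2\ka\sH_\pm'+(1+2\ka(a-1)y)\sH_\pm-\sG_\pm'\Big),
\end{gathered}
\end{equation}
with $\wh\sG_\pm,\wh\sH_\pm\to0$ as $\eta\to\pm\infty$. We use it only at $\ka=0$, and differentiated once at $\ka=0$. At $\ka=0$ it reads $f=s\cT f$, where
\begin{gather*}
\cT f=\tfrac12(1-\pa_y^2)^{-3}\sum_\pm(\sH_\pm''+\sH_\pm-\sG_\pm'),\\
\sG_\pm=R_\pm(f''+f),\qquad \sH_\pm=R_\pm\big(f'-(1-\pa_y^2)^{-1}\sG_\pm\big).
\end{gather*}
Finally let
\[
\mathsf h=\tfrac12\big(f'^2+J^{-2}f^2\big)-\ka J^{-1}ff',\qquad
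B(f)=\mathrm{p.v.}\!\int\frac{\mathsf h'}y\,dy\Big|_{\ka=0}.
\]

\begin{lemma}\label{mode}
The operator $\cT$ is compact on $W^{9/4}$. There are $s>0$ and a real even $f_*\in W^{9/4}$, for $\theta=\frac14$, with the following properties.

(i) $1/s$ is an algebraically simple eigenvalue of $\cT$, with eigenfunction $f_*$. For integers $l\ge2$, $l^2/s$ is not an eigenvalue.

(ii) $B(f_*)>0$.

(iii) The derivative of \eqref{streak} with respect to $\ka$, at $(f_*,\ka=0)$ and fixed $s$, has a unique odd solution $\dot f$. The resulting derivative $\cD(a)$ of $\mathsf h'(0)$ is affine in $a$, and $\cD(1)<0<\cD(\frac12)$.
\end{lemma}

Lemma \ref{mode} is proved in the appendix. We first prove Lemma \ref{scalar}.

\begin{proof}
Since $iky$ becomes $-k\pa_\eta$, integration from $t=+\infty$ gives
\begin{equation}\label{kernel}
\begin{gathered}
|\wh g(t)|\le\frac1{|k|}\int_t^\infty K(t,t')|\wh F(t')|dt',\\
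K(t,t')=\exp\Big(-D^{-3}\int_t^{t'}(s^2+\Lambda_0^2-\theta^2)ds\Big).
\end{gathered}
\end{equation}
The homogeneous solution grows superexponentially, so $g$ is unique. Let $K_1=\exp(-\frac14D^{-3}\int_t^{t'}(s^2+\Lambda_0^2)ds)$. As $D\ge1$ and $\int_t^{t'}s^2ds\ge(t'-t)^3/12$, we have $e(t)K\ls C_0e(t')K_1$. It remains to use $M(t)\le M(t')$ and
\[
\int_{-\infty}^{t'}K_1dt\ls D,\qquad \int_{-\infty}^{t'}D^{-3}(t^2+\Lambda_0^2)K_1dt=4,\qquad\int_{-\infty}^{t'}M'dt\le M(t').\qedhere
\]
\end{proof}

Next we prove Lemma \ref{system}.

\begin{proof}
For $k=0$, one solves a Stokes problem for $(q_2,q_3)$ and then a scalar equation for $q_1$, and the bounds are immediate. Let $k,l\ne0$ and $\xi=\Lambda+|t|$. Put $\Om=(\pa_y^2-\Lambda^2)q_2$ and $\Upsilon=\rho(lq_1-\la^2kq_3)/\Lambda$. Eliminating $\pi$ gives $A\Om=-\Lambda^2F_2-(ikF_1+ilF_3)'$, and
\[
|\wh{A\Om}|\ls\Lambda\xi|\wh\bF|_j,\qquad|\wh{A\Upsilon}|\ls|\wh\bF|_j+\rho|\wh q_2|,\qquad
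|\wh\bq|_j\ls\frac{|\wh\Om|}{\Lambda\xi}+|\wh\Upsilon| .
\]
For $t\le t'$ we have
\[
\frac{\xi(t')}{\xi(t)}+\xi(t')\int_t^{t'}\xi^{-2}\ls\frac{\Lambda+t'_+}{\Lambda+t_+}.
\]
Since $K(t,s)K(s,t')=K(t,t')$, the function $(\Lambda+t_+)|\wh\bq|_j$ obeys \eqref{kernel} with source $C(\Lambda+t_+)|\wh\bF|_j$. The weight $\fm_j/(\Lambda+t_+)$ satisfies \eqref{adm}, so the proof of Lemma \ref{scalar} applies. The divergence of \eqref{plane} gives $\xi|\wh\pi|\ls|\wh\bF|_j+\rho|\wh q_2|$, which bounds the pressure.

For $l=0$, the weight $\fm_j/(\Lambda+|t|)$ is nondecreasing, and Lemma \ref{scalar} applies directly. The last bound on $\om$ follows from \eqref{kernel} and $\int_{-\infty}^{t'}\br t^{-2}dt\ls\br{t'_-}^{-1}$.
\end{proof}

\section{The long-wave problem}
Let $\al_p\in(2\pi/\ell)\mathbb N$, $m\in\mathbb N$ and $0<r_c<1$. Let $\phi$ be the polar angle. Set
\begin{equation}\label{scal}
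\begin{gathered}
\ka=\frac1m,\quad \al=\al_pr_c,\quad\la=\al\ka,\quad\ep=\la^{1/2},\quad R=\frac1{r_c},\quad\mu=\de^3=\frac{\nu m^3}{2\al_pr_c^4},\\
x=-\al_p(X_1-ct),\qquad r=\frac{|X'|}{r_c},\qquad y=\frac{r^2-1}{2\ka},\qquad z=m\phi .
\end{gathered}
\end{equation}
Thus $J=r^2$, and the cross-section carries the flat metric $J^{-1}dy^2+Jdz^2$. We measure axial velocity in units of $2r_c^2\ka$ and transverse velocity in units of $2r_c^2\ka\la$. In the moving frame we write the velocity as $(y+u_1)\pa_x+u_2\pa_y+u_3\pa_z$. Then \eqref{NS} becomes
\begin{equation}\label{full}
(y\pa_x-\mu\Delta_\la)\bu+u_2e_1+\bu\cdot\na\bu+\na_\la p=0,\qquad\pa_xu_1+\pa_yu_2+\pa_zu_3=0 .
\end{equation}
Here $\Delta_\la=\la^2\pa_x^2+\Delta_\perp$, $\na_\la=(\la^2\pa_x,J\pa_y,J^{-1}\pa_z)$, and derivatives of vectors are covariant. We take $u_1,u_2$ even and $u_3$ odd in $z$. We require $\bu_{\ne}=0$ on the wall $r=R$, and normalize $\ov{u_1}(0)=0$. The no-slip condition then determines the speed:
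\begin{equation}\label{speed}
c=1-r_c^2+2r_c^2\ka\,\ov{u_1}|_{r=R}.
\end{equation}

Write $\bu=\bU+\ep\bq$ with $\bU=[\bu]=(U,V,0)$, and put $\la\om=U_y-\la^2V_x/J$. We add an artificial source containing $\sg=e^{-\pi y^2}$, and obtain
\begin{align}
&(y\pa_x+\bU\cdot\na-\mu\Delta_\la)\bq+q_2e_1+\bq\cdot\na\bU+\ep\big(\bq\cdot\na\bq-[\bq\cdot\na\bq]\big)+\na_\la\pi=0,\label{q}\\
&(y\pa_x+\bU\cdot\na-\mu\la^2\pa_x^2)\om-\mu(J\om)_{yy}+\mathrm{curl}[\bq\cdot\na\bq]=\mu\sigma\sg\sin x,\label{om}\\
&\mu J\ov U'=\ov{UV}+\la\ov{q_1q_2},\qquad\ov U(0)=0,\label{mean}
\end{align}
where $\mathrm{curl}\,\bF=\pa_yF_1-\la^2\pa_xF_2/J$. Note that $\pa_y\ov{UV}=\la\ov{V\om}$. For $\sigma=0$ this system is equivalent to \eqref{full}. Let
\[
\cP\bu=(-u_1,-u_2,u_3)(-x,-y,z+\pi),\qquad\cP\om=\om(-x,-y),\qquad\cP\sigma=-\sigma .
\]
The map $\cP$ changes $\ka$ into $-\ka$ in these equations.

Write $\bU_{\ne}=\la(\psi_y,-\psi_x,0)$, so that $\om_{\ne}=\psi_{yy}+\la^2\psi_{xx}/J$. In the absence of the wall,
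\[
\psi_k=-\int\cG_k\om_kdy',\qquad \cG_k=\ka^{-1}rr'I_1(\al|k|\min(r,r'))K_1(\al|k|\max(r,r')),
\]
where $I_n,K_n$ are the modified Bessel functions. For fixed $k,y,y'$, Taylor's formula gives
\begin{equation}\label{green}
\la|k|\cG_k=c_k\big(1+\ka a_k(y+y')\big)-\tfrac12\la|k||y-y'|+O(\ka^2),
\end{equation}
where
\[
c_k=\al|k|(I_1K_1)(\al|k|),\qquad a_k=\frac{\al|k|}2\Big(\frac{I_0}{I_1}-\frac{K_0}{K_1}\Big)(\al|k|).
\]
Both sequences are bounded. By the maximum principle $\cG_k$, and hence $c_k/|k|$, is strictly decreasing in $|k|$. The standard expansions of $I_n,K_n$ give $a_1\to1$ as $\al\to0$, and $a_1\to\frac12$ as $\al\to\infty$. By Lemma \ref{mode} we can fix $\al_1<\al_2$ such that
\begin{equation}\label{signs}
\cD(a_1)<0\ \text{ for }\al=\al_1,\qquad \cD(a_1)>0\ \text{ for }\al=\al_2 .
\end{equation}
From now on $\al\in[\al_1,\al_2]$.

We keep the terms of order zero, and those terms of order $\ka$ which break the symmetry $\cP$. This defines the \emph{long-wave problem}. It consists of \eqref{q} and \eqref{om} with $\la=\ep=0$, with $\ov\om$ decaying in $y$, and with $\bU$ replaced by $(\ka\zeta,V-\ka y\zeta_x,0)$. Here $V$ and $\zeta$ are functions of $x$ with mean zero, given by
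\begin{equation}\label{BS}
V_k=i\sgn k\;c_k\int(1+\ka a_ky)\om_kdy,\qquad\zeta_x=-\mathsf aV,\qquad(\mathsf aV)_k=a_kV_k .
\end{equation}
We remove translations in $x$ by requiring $\mathrm{Im}\int\om_1dy=0$. Again, the problem is used only at $\ka=0$ and differentiated once there.

Let $\mathcal C$ be the class of $(\bq,\om,\sigma)$ such that, with $\theta=\frac18$,
\[
\sum_j\br j^2(2\de^{1/2})^{-|k|}\big(\|\bq_j\|_3+\|\om_j\|_1\big)<\infty .
\]

\begin{proposition}\label{long}
There is $\mu_0>0$ such that the following holds for $0<\mu\le\mu_0$.

(i) At $\ka=0$ the long-wave problem has a $\cP$-invariant solution with $\sigma=0$, depending continuously on $(\mu,\al)$. It has the form $\bq=(u\cos z,v\cos z,w\sin z)$, with $V_1\ne0$ and $\ov u\ne0$. Its modes satisfy $\|\bq_j\|_n+\|\om_j\|_n\ls\br k^{C(n)}\de^{|k|/2}$ for every $n$, with $\theta=\frac14$ and constants depending on $\mu$.

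(ii) The linearization at this solution has no nonzero solution in $\mathcal C$.

(iii) If the problem differentiated with respect to $\ka$ has a solution in $\mathcal C$, then its component $\dot\sigma$ is positive for $\al=\al_1$ and negative for $\al=\al_2$.
\end{proposition}

\begin{proof}
\emph{Step 1: scalar equations.} Take $\bq$ as in (i). At a solution with $\ka=\sigma=0$, integration of \eqref{om} gives $\int y\om_kdy=0$ for $k\neq0$. So the term $\ka a_ky$ in \eqref{BS} can be dropped.

We use Prandtl's transposition, replacing $y$ by $y+\ka\zeta$ and $v$ by $v+\ka\zeta_xu$. Up to $O(\ka^2)$ this removes $\zeta$, except that the term $uV_x$ in the radial equation becomes $u(V_x+2\ka y\,\mathsf aV_x)$. Let $\cL_V=y\pa_x+V\pa_y-\mu\Delta_\ka$. The axial equation is $\cL_Vu+v=0$. Since $w=-u_x-v_y$, the curl of the transverse equations is
\[
\cL_V\big(\Delta_\ka v+(Ju_x)_y\big)=Jw_x+u\big(V_x/J+2\ka y\,\mathsf aV_x\big).
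\]
We have $\cL_Vu_x=-v_x-V_xu_y$, and $\cL_V\pa_yJ-\pa_yJ\cL_V=-J\pa_x+2\ka(V\pa_y-\mu\Delta_\ka)$. Hence $\Om=\Delta_\ka v+2\ka u_x$ satisfies
\begin{equation}\label{sc1}
\begin{gathered}
\cL_Vu+v=0,\\
\cL_V\Om=V_x(Ju_{yy}+u/J)+2\ka yu\,\mathsf aV_x-2\ka(V\pa_y-\mu\Delta_\ka)u_x .
\end{gathered}
\end{equation}
Conversely, \eqref{sc1} gives back $w$ and the pressure.

The curl term in \eqref{om} is $\frac12\pa_y((u^2)_x+(uv)_y)$. We eliminate $uv$ by multiplying the axial equation by $u$. Then $Z=\om-\frac14(u^2)_{yy}$, which has the same $y$-integral as $\om$, solves
\begin{equation}\label{sc2}
\begin{gathered}
(y\pa_x+V\pa_y)Z-\mu(JZ)_{yy}=\mu E_{yy}+\mu\sigma\sg\sin x,\\
E=\tfrac12(Ju_y^2+u^2/J)-\ka uu_y .
\end{gathered}
\end{equation}

\emph{Step 2: the limit $\de\to0$ at $\ka=0$.} Constants in this step are independent of $\de$. Let $\Delta=\pa_y^2-1$, and write
\[
V=\mu b,\qquad u=f(y)+\mu\wt u,\qquad\Om_{\ne}=\mu\wt\Om,\qquad Z_{\ne}=\mu\wt Z,
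\]
where $f=\ov u$. Put $P=A\wt u$, $Q=A\wt\Om$ and $T=A\wt Z$, with $\Lambda_0=1,1,0$ respectively. The nonzero modes of \eqref{sc1} and \eqref{sc2} become
\begin{equation}\label{PQT}
\begin{aligned}
P&=-\Delta^{-1}\wt\Om-bf'-\mu(b\wt u_y)_{\ne},\\
Q&=b_x(f''+f)+\mu\big(b_x(\wt u_{yy}+\wt u)-b\wt\Om_y\big)_{\ne}-\mu b\,\Om_0',\\
T&=b\ov E'+(E_{\ne})_{yy}+\sigma\sg\sin x-\mu(b\wt Z_y)_{\ne}-\mu b\,\ov{b\wt Z},
\end{aligned}
\end{equation}
where $\Delta\Om_0=\ov{b\wt\Om_y}-\ov{b_x(\wt u_{yy}+\wt u)}$. The remaining equations are $\mathrm{Re}\,b_1=0$ and
\begin{equation}\label{fb}
f=\Delta^{-2}\Om_0+\mu\Delta^{-1}\ov{b\wt u_y},\qquad b_k=i\sgn k\;c_k\int\wt Z_kdy .
\end{equation}

Let $p(t)=\min(\br t,1/\de)$, $n=p(t_+)^{5/4}$, and $\mathsf w_k=|k|\varrho^{|k|-1}$ with $\frac12\le\varrho\de^{1/2}\le1$. Note that $\br t\approx p\br{\de t}$. Define
\begin{gather*}
\|P\|_{(1)}=\sum\mathsf w_k\int n|\wh P_k|,\qquad\|Q\|_{(2)}=\sum\frac{\mathsf w_k}{|k|}\int\frac np|\wh Q_k|,\\
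\|T\|_{(3)}=\sum\mathsf w_k\int\frac n{\br t}|\wh T_k| .
\end{gather*}
The weights $n$ and $n/p$ are nondecreasing, and $n/\br t$ satisfies \eqref{adm} with $C_0\ls|k|^{1/3}$. Lemma \ref{scalar} gives
\[
\|\br{\de t}^2\wt u\|_{(1)}\ls\frac{\|P\|_{(1)}}\de,\qquad\|\br{\de t}^2\wt\Om\|_{(2)}\ls\frac{\|Q\|_{(2)}}\de,\qquad\|\br{\de t}\wt Z\|_{(3)}\ls\frac{\|T\|_{(3)}}\de,
\]
together with pointwise bounds on the Fourier transforms which do not lose $\de^{-1}$. From \eqref{kernel} and $\int_{-\infty}^{t'}n\br t^{-2}dt\ls(n/p)(t')$ we also get
\begin{equation}\label{Z0}
\|\Delta^{-1}\wt\Om\|_{(1)}\ls\|Q\|_{(2)},\qquad\Big|\int\wt Z_kdy\Big|\ls\int_{t>0}\frac{|\wh T_k|}{\br{\de t}} .
\end{equation}

In a product of two nonzero modes, the weight $\mathsf w_kn$ of the output is at most $C\de^{-3/4}$ times the product of the weights of the factors. Indeed, if the two values of $k$ have the same sign, $n$ is submultiplicative and we lose $\varrho$. If they have opposite signs, we lose $\de^{-5/4}$ in $n$ but gain $\varrho^{-1}$ in $\mathsf w_k$.

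Let $(f,b,\sigma)$ lie in a bounded set of $W^{9/4}\times\ell^1(\mathsf w)\times\mathbb R$. We estimate the terms of \eqref{PQT}, using $\br t\ls\de^{-1}\br{\de t}$.
\begin{itemize}
\item The terms $bf'$, $b_x(f''+f)$ and $b\mathsf h'$ are bounded.
\item The terms of the form $\mu(\cdots)_{\ne}$ have operator norm $\ls\de^3\de^{-3/4}\de^{-2}=\de^{1/4}$.
\item The terms $\mu b\Om_0'$, $\mu b\,\ov{b\wt Z}$ and $b(\ov E-\mathsf h)'$ are $O(\de^{3/4})$, because $n\le\de^{-5/4}$.
\item The part of $(E_{\ne})_{yy}$ which is quadratic in $\wt u$ is $\ls\de^6\de^{-3/4}\de^{-5}=\de^{1/4}$.
\item The rest of $(E_{\ne})_{yy}$ is $\pa_y^2E_1$, where $E_1=\mu(f'\wt u_y+f\wt u)$. It satisfies $\|\pa_y^2E_1\|_{(3)}\ls\|f\|_{9/4}\|P\|_{(1)}$ and $\sum\mathsf w_k\|E_{1,k}\|_0\ls\de$.
\end{itemize}
Thus Neumann series give a unique bounded solution $(P,Q)$ of \eqref{PQT}, and then a unique bounded $T$. The term $\pa_y^2E_1$ contributes $O(\de^{1/2}+\de^{1/16})$ to the second bound in \eqref{Z0}, as one sees by splitting the integral at $t=\de^{-1/4}$.

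We substitute this solution into \eqref{fb}. The pointwise bounds give $|\wh{\Delta^{-2}\Om_0}|\ls\br t^{-4}(\|P\|_{(1)}+\|Q\|_{(2)})$, and the other term in the equation for $f$ is $O(\de^{3/4})$ in $W^{9/4}$. The explicit kernel of $A^{-1}$ gives
\[
\big|\wh{ikA^{-1}F}-\wh{R_{\sgn k}F}\big|\ls(\de\br t)^{1/8}\|F\|_{1/8}.
\]
Hence the right sides of \eqref{fb} converge, uniformly on bounded sets, to those of
\begin{equation}\label{limit}
f=\ov{b^2}\,\cT f,\qquad b_k=\frac{c_k}{|k|}\big(B(f)+i\pi\sgn k\;\mathsf h'(0)\big)b_k+\frac\pi2c_1\sigma\mathbf 1_{|k|=1}.
\end{equation}
All the maps extend holomorphically to complex arguments with the same bounds. So the convergence holds in $C^1$.

By Lemma \ref{mode}(ii), we may normalize $f_*$ so that $c_1B(f_*)=1$. Then $(f,b,\sigma)=(f_*,\sqrt{2s}\sin x,0)$ solves \eqref{limit}. The linearization is invertible, uniformly in $\varrho$. Indeed, the modes $|k|\ge2$ are diagonal, with factors $1-c_k/(|k|c_1)$ bounded below. In the homogeneous equation for $f$, simplicity of the eigenvalue gives $\dot b_1=0$ and $\dot f\in\mathbb Rf_*$. The equation for $b_1$ then gives $\dot f=0$ and $\dot\sigma=0$.

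The implicit function theorem now yields a solution for small $\de$. We apply it in the \emph{strong} norms ($\theta=\frac14$, $\varrho=\de^{-1/2}$) and in the \emph{weak} norms ($\theta=0$, $\varrho=\frac12\de^{-1/2}$). By local uniqueness the two solutions coincide and are $\cP$-invariant, so $\sigma=0$. Since $A^{-1}$ gains two $y$-derivatives at the cost of a power of $k$, (i) follows.

A solution of the linearized problem in $\mathcal C$ has finite weak norms. By uniqueness in the linearization of \eqref{PQT}, its harmonics $l=0,1$ solve the linearization of \eqref{fb}. So they vanish.

\emph{Step 3: the harmonics $l\ge2$.} These decouple in the linearized problem. After the substitution $y\to ly$, they solve \eqref{sc1} with $\ka=0$ and $(\de,b)$ replaced by $(l\de,b/l)$. The $L^2$ energy estimates for the two equations give
\[
\mu l^3\|u\|_{H^1}\le\|v\|_{L^2}\le\|\Om\|_{H^1}\le l^{-1}\|b_x\|_{L^\infty}\|u\|_{H^1}.
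\]
Thus the solution vanishes if $l\ge C\de^{-3/4}$. Otherwise $l\de\ls\de^{1/4}$, and Step 2 applies and gives $f=sl^{-2}\cT f+o(1)f$. By Lemma \ref{mode}(i), $f=0$, and then $P=Q=0$. This proves (ii).

\emph{Step 4: the derivative in $\ka$.} By (ii) the derivative is unique, so it is odd under $\cP$. With the phase condition this gives $\dot b_1=0$, and $\dot f$ is odd.

Differentiating \eqref{sc1} and \eqref{sc2} produces the linearization of \eqref{PQT} and \eqref{fb}, with sources. Each source comes from a term estimated in Step 2, or from one of $\mu\wt u_{yy}$, $\mu\wt\Om_{yy}$, $\mu\wt Z_{yy}$. It is obtained by inserting a factor $y$ or $k$, or by removing $y$-derivatives. One of them involves the decaying primitive of $\ov{b\wt Z}$, which exists because $\int\ov{b\wt Z}dy=0$ by \eqref{fb}. The last three terms are bounded in their norms by Lemma \ref{scalar}, up to a power of $k$. The strong norms absorb $y$ and powers of $k$. So all sources are bounded in the weak norms, uniformly in $\de$. By Step 2, so is the derivative.

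Let $\de\to0$ along a subsequence. The Fourier transforms of $\wt u,\wt\Om,\wt Z$ and of their $\ka$-derivatives are locally bounded in $BV$. They are $O(t^{-1/4})$ for $1\le t\le1/\de$. Every term with a factor $\mu$ tends to zero as a distribution. The integral in \eqref{Z0} has uniformly small tails, by the weight $n/\br t$. We may therefore pass to the limit. For $k=\pm1$ write the limits as $\wt u_k=ib_k\sH_\pm/k$ and $\wt\Om_k=b_k\sG_\pm$. Then \eqref{sc1} becomes the derivative of \eqref{streak} with $a=a_1$. Also $\ov Z$ becomes $-\ov E/J=-\mathsf h$. The real part of the equation for $b_1$ in \eqref{limit} now gives
\[
\dot\sigma\to-\sqrt{2s}\;\cD(a_1),
\]
with $\cD$ computed for the normalized $f_*$. By \eqref{signs}, (iii) follows.
\end{proof}

\section{Nonlinear travelling waves}
In this section $\mu$ lies in a fixed compact subinterval of $(0,\mu_0]$, and constants may depend on this interval. We take
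\[
L=(\ln m)^2,\qquad R\approx(\ln m)^3 .
\]
Let $\chi$ be an even smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_L=\chi(y/L)$. In the pipe, we multiply the source in \eqref{om} by $\chi_L$.

\begin{proposition}\label{pipe}
For large $m$, the system \eqref{q}--\eqref{mean} has a solution with $\bu_{\ne}=0$ on the wall, depending continuously on $(\mu,\al,R)$. Its modes $(1,0)$ and $(0,1)$ are nonzero, and
\[
\|u_1\|_{W^{1,\infty}}+\la\|(u_2,u_3)\|_{W^{1,\infty}}\ls\ep,
\]
where lengths are measured in the metric of the cross-section. Moreover $\sigma>0$ for $\al=\al_1$, and $\sigma<0$ for $\al=\al_2$.
\end{proposition}

This proposition implies Theorem \ref{main}. Indeed, choose $\al_p\in(2\pi/\ell)\mathbb N$ with $\al_p\approx|\ln\nu|^3$. Choose any $m$ with
\[
\mu_0/8\le\nu m^3\al_p^3/(2\al_1^4)\le\mu_0,
\]
and let $r_c$ run through $[\al_1/\al_p,\al_2/\al_p]$. Then $\mu$ stays in a fixed compact interval, and $\sigma$ changes sign. At a zero of $\sigma$ we have a solution of \eqref{NS}, which is smooth by elliptic regularity.

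Since $\nu\approx(r_c/m)^3$, its distance from $\mathcal U_*$ is $\ls r_c^2\ka\ep\ls\nu^{1/2}$. The gradient of the difference is $\ls r_c\ep\ls\nu^{1/6}$. The bound on $c$ follows from \eqref{speed}. There are $\approx\nu^{-1/3}|\ln\nu|^{-3}$ admissible values of $m$, and they give different minimal azimuthal periods.

We now prove Proposition \ref{pipe}. We first solve an inner problem on $y\in\mathbb R$, and then correct its exponentially small error.

\subsection{The inner problem}
The unknown is $h=(\bF,G,\sigma)$. Here $\bF$ has modes $l\ne0$, and $G$ has modes $l=0$, $k\ne0$. We use the norm
\[
\|h\|=|\sigma|+\sum_j\br j^N\|h_j\|_j,
\]
with $N$ large and $\theta\in\{\frac18,\frac14\}$. Put $\bq=S\bF$ and $\om_{\ne}=A^{-1}G$. In the inner problem, $J$ means $1+2\ka y\chi_{2L}$, and all the other metric coefficients are cut off in the same way.

Let $\iota_k=1$ for $|k|\le m/\al_1$, and $\iota_k=0$ otherwise. Define
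\[
\psi_k^\flat=(\pa_y^2-\la^2k^2/J-\iota_k)^{-1}\om_k,\qquad\psi_k^\sharp=\iota_k\int\cG_k\chi_L\psi_k^\flat dy',\qquad V^0=-\la\psi_x^\sharp|_{y=0}.
\]
The inverse exists by a Neumann series, since $\la^2k^2+\iota_k\ge1$ and $\ka L\ll1$. The inner axisymmetric velocity is $\bU=V^0e_2+\bU^\flat+\bU^\sharp+\chi_{2L}\ov Ue_1$, where
\[
\bU^\flat=\la(\psi^\flat_y,-\psi^\flat_x,0),\qquad\bU^\sharp=\chi_{2L}\big(\la(\psi^\sharp_y,-\psi^\sharp_x,0)-V^0e_2\big).
\]
The mean is defined by
\[
\ov U=\la\int_0^y\ov\om,\qquad\mu J\ov\om=\ov{q_1q_2}+\int_{-\infty}^y\Big(\ov{V\om_{\ne}}-\sg\int_{\mathbb R}\ov{V\om_{\ne}}\Big).
\]
Insert these fields into \eqref{q} and into the nonzero modes of \eqref{om}. Together with the phase condition, the equations take the form $\Phi(h):=h-\mathcal N(h)=0$, where $\mathcal N$ is a cubic polynomial.

Let $\Phi_0$ be the corresponding map for the long-wave problem at $\ka=0$, in the norm with $\la=0$. There $\int\ov{V\om_{\ne}}=0$ automatically, by \eqref{BS}. Let $h^0$ be the zero of $\Phi_0$ given by Proposition \ref{long}.

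In a product of modes $j'$ and $j''$ with $|j''|\le|j'|$, we call the first factor high and the second low. The fields $\ov U$ and $\ov\om$ count as low factors with $j''=0$. The symbol $\ba$ denotes a high factor $\bq$ or $\ep^{-1}\bU^\flat$.

\begin{lemma}\label{product}
There is an absolute $N_0$ such that each term of $\mathcal N$ coupling $j'$ and $j''$ has norm
\[
\ls\br{j''}^{N_0}\big(\br{j'}^{-1/6}+\la^{1/8}\big).
\]
The only exceptions are the terms $\ep q_1\pa_x\ba$, with $q_1$ low, whose norm is $\ls\br{j''}^{N_0}\min(\ep\br{k'}^{1/3},1)$. For fixed $j',j''$, all terms converge in operator norm to those of $\Phi_0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
We allow powers of $\br{j''}$ without mention. When $j'$ is replaced by $j=j'+j''$, the quantities $\Lambda,\rho,\tau$ change by at most such a factor. Moreover
\begin{equation}\label{mult}
\fm_j(\eta'+\eta'')\ls\br{j''}^2\br{\eta''}\,\fm_{j'}(\eta').
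\end{equation}
This is clear if $k$ and $k'$ have the same sign, and otherwise $|k|,|k'|\le|k''|$. The same bound holds for $\fm_j/(\Lambda+|t|)$ between modes with $l=0$. So a low factor, or its gradient, is needed only in $W^1$. For the high factor we use
\begin{equation}\label{gain}
\frac{\Lambda+|t|}d\ls\br j^{-\frac13},\qquad\frac\rho d\ls\min(\br k^{\frac13},\la^{-\frac13}),\qquad\frac{\br k}d\ls\min(\br k^{\frac13},\ep^{-1}).
\end{equation}
For the vorticity equation we also use $\|\mathrm{curl}\,\bF\|_j\ls\tau\|\bF\|_j$ and $\tau\le\ep+\br k^{-1/2}$.

By Lemma \ref{system}, $\|d\,\bU^\flat\|_j\ls(\la/\tau)\|G\|_j\le\ep\|G\|_j$. If $\iota_k=1$, it also gives $\|\psi_k^\flat\|_0\ls|k|^{-3/2}\|G\|_j$ and $\|\psi_k^\flat\|_1\ls|k|^{-7/6}\|G\|_j$. We have $\la|k|\cG_k+|\pa_y\cG_k|\ls1$ for $|y|,|y'|\le4L$. Using the equation for $\psi^\sharp$, we obtain
\begin{equation}\label{sheet}
|V_k^0|\ls|k|^{-\frac32}\|G\|_j,\qquad|k|\|U_k^\sharp\|_2+\|V_k^\sharp\|_2\ls\la L^2|k|^{-\frac16}\|G\|_j,
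\end{equation}
where the last two norms are taken with $\theta=0$. These two fields are always multiplied by a factor which carries the weight $\theta$. As low factors, $\bq,\om,\ov\om,V^0$ are bounded, and $\bU^\flat,\bU^\sharp,\chi_{2L}\ov U$ are $O(\la^{3/4})$, in $W^2$.

We now list the terms.
\begin{itemize}
\item Terms coming from the metric have coefficients $O(\ka L)$. They contain at most two derivatives of the velocity or of $\om$, or one derivative of the pressure, or they are small multiples of the products below. By Lemma \ref{system} the linear ones are $O(\ka L\la^{-1/3})$.
\item With $V^0$ low, the terms are $V^0\bq_y+q_1V^0_xe_2$ and $V^0\om_y$. They cost a factor $\Lambda+|t|$, so they are $O(\br{j'}^{-1/3})$.
\item With $\bU^\flat$, $\bU^\sharp$ or $\chi_{2L}\ov U$ low, the terms are $O(\la^{3/4}\ep^{-1})$ by \eqref{gain}.
\item With $V^0$ or $\bU^\sharp$ high, the terms cost at most $|k'|$ times the left sides of \eqref{sheet}. They are $O(|k'|^{-1/2}+\la^{1/6}L^2)$.
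\item With $\bU^\flat$ high and $\om$ or $\ov\om$ low, they are $\ls\ep(1+\rho)/d\ls\la^{1/6}$.
\item The remaining terms are parts of $\bq\cdot\na\ba+\ba\cdot\na\bq$ with $\bq$ low, multiplied by $\ep$ or by $\tau$. Except for $q_1\pa_x\ba$, their symbols are $\ls(\Lambda+|t|+\rho)|\ba|_j$. By \eqref{gain} they are $O(\br{j'}^{-1/6}+\la^{1/6})$. The same bound holds for $\br k^{-1/2}q_1\pa_x\ba$. The last inequality of \eqref{gain} gives the stated bound for $\ep q_1\pa_x\ba$.
\end{itemize}
For fixed frequencies, $S$ and $A^{-1}$ converge by the resolvent identity, and $V_k^0$ converges by \eqref{green}. All terms absent from $\Phi_0$ contain a positive power of $\la$.
\end{proof}

\begin{lemma}\label{inner}
For large $m$, $\|D\Phi(h^0)^{-1}\|\ls1$, and $\Phi(h^0)\to0$ as $m\to\infty$. Suppose that $h\to h^0$ and $\Phi(h)=o(\ka)$ in the norm with $\theta=\frac14$ and $N$ large. Then $\sigma/\ka$ converges to the number $\dot\sigma$ of Proposition \ref{long}(iii). The convergence is uniform in the parameters.
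\end{lemma}

\begin{proof}
The convergence $\Phi(h^0)\to0$ follows from Lemma \ref{product} and the rapid decay of $h^0$ in $j$. Write $D\Phi_0(h^0)=I-T_0$ and $D\Phi(h^0)=I-T_\la$. Let $\Pi$ be the projection on $\sigma$ and on the modes $|j|\le j_0$.

We first invert $I-T_0$. By Lemma \ref{product}, $\Pi T_0\Pi\to T_0$ in norm as $j_0\to\infty$. For fixed $j$ with $k\ne0$, the fields $\bq_j$ and $\om_j$ have one more $y$-derivative than is needed, and their Fourier transforms are bounded in $BV$. So the terms containing them are compact. So are the terms in which the unknown is multiplied by a fixed decaying function. What is left is the action of $V^0$ on the modes $k=0$ of $\bq$. It produces only modes $k\ne0$, so its square is zero. Thus $I-T_0$ is Fredholm of index zero.

Suppose that $(I-T_0)\dot h$ has finite norm with the additional weight $(2\de^{1/2})^{-|k|}$. The truncations of this weight are submultiplicative, so $\|(I-\Pi)T_0\|\le\frac12$ in all the truncated norms, for one $j_0$. Removing the truncation, we see that $\dot h$ defines an element of $\mathcal C$. By Proposition \ref{long}(ii), $I-T_0$ is injective, hence invertible.

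Next we treat the exceptional terms of $T_\la$. They are $o(1)$ unless the low factor comes from $h^0$, $|k'|\ge m^{5/4}$ and $|k''|\le|k'|/2$. On the modes $|k|\ge m$ we insert into the norm the ghost weight
\[
M(t)=\exp\Big(\Gamma\ep\int_{-\infty}^t\mathbf 1_{|t'|\le\Gamma/\ep}dt'\Big),\qquad1\le M\le e^{2\Gamma^2}.
\]
Since $d\ge\la|k||t|$, we have $\Gamma\ep|k|\le|k|M'/M+d$. By Lemma \ref{system}, $\|M\ep k\ba\|_j\ls\Gamma^{-1}\|Mh_j\|_j$, up to $o(1)$ when $\ba=\ep^{-1}\bU^\flat$. The constant is independent of $\Gamma$. Also $M(t+t')\le(1+C_\Gamma\ep|t'|)M(t)$. So in the new norm, which is equivalent to the old one,
\[
\|T_\la-\Pi T_0\Pi\|\le C\Gamma^{-1}+C_\Gamma j_0^{-1/6}+o(1).
\]
The inverse of $I-\Pi T_0\Pi$ is bounded independently of $\Gamma$ and of large $j_0$. Choosing $\Gamma$, then $j_0$, then $m$, we obtain the bound on $D\Phi(h^0)^{-1}$.

Finally, put $\Phi^\cP=\cP\Phi\cP$. All cutoffs are even, so $\Phi$ and $\Phi^\cP$ differ only through the metric and the reflection of $\cG_k$. Lower $\theta$ from $\frac14$ to $\frac18$, and lower $N$ by a fixed amount. This absorbs the factors $y$ and $k$. Then $(\Phi-\Phi^\cP)/(2\ka)$ is bounded and Lipschitz on bounded sets. By \eqref{green}, its value at $h^0$ converges to the $\ka$-derivative $\dot\Phi$ of the long-wave problem.

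Since $\Phi^\cP(\cP h)=o(\ka)$, we have $\Phi(h)-\Phi(\cP h)=(\Phi^\cP-\Phi)(\cP h)+o(\ka)$. As $h$ and $\cP h$ both tend to $h^0$, it follows that
\[
\big(D\Phi(h^0)+o(1)\big)\frac{h-\cP h}{2\ka}=-\dot\Phi+o(1).
\]
Hence $(h-\cP h)/(2\ka)\to-(I-T_0)^{-1}\dot\Phi$, which defines an element of $\mathcal C$. The last component of the left side is $\sigma/\ka$. Uniformity follows from continuity on the compact set of parameters.
\end{proof}

\subsection{The outer problem}
From now on $\theta=\frac14$ and $\|h\|\ls1$. We write $m^{-\infty}$ for a quantity smaller than every power of $m^{-1}$. Define the divergence-free field
\[
\bu_h=\la(\pa_y,-\pa_x,0)\Big(\chi(8r/R)(\chi_L\psi^\flat+\psi^\sharp)\Big)+\ep\big(\chi_L\bq-\pa_z^{-1}(\chi_L'q_2)e_3\big).
\]
It is regular on the axis and vanishes for $r\ge R/4$. Let $\bU_h=(U_h,V_h,0)$ be its axisymmetric part, and let $\Om_h=\pa_yU_h-\la^2\pa_xV_h/J$.

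We eliminate the mean flow by \eqref{mean}, and we write $\mathcal F(\bu_{\ne},\sigma)$ for the residual of the remaining equations. For $l\ne0$ it is a force modulo gradients, and for $l=0$ it is a source of vorticity. We use the spaces
\[
\|\bR\|_{\mathcal X}=\sum\br j^{N-1}\|\bR_j\|_{H^3},\qquad\|F\|_{\mathcal Y}=\sum_{l\ne0}\br j^{N-1}\|F_j\|_{H^1}+\sum_{l=0}\br j^{N-1}\|F_j\|_{L^2}.
\]
Here $\bR$ is divergence-free, has mean zero and vanishes on the wall. The Sobolev norms are those of the three-dimensional pipe.

Outside $\mathrm{supp}\,\chi_L$, each mode of the stream function of $\bU_h$ is a constant times a real function. So $\ov{U_hV_h}=0$ there. Consequently the mean flow $\ov U$ of $\bu_h$ agrees with the inner one up to $m^Ce^{-L/4}$, and it is constant on each side of the layer. Therefore
\begin{equation}\label{resid}
\mathcal F(\bu_h,\sigma)=\chi_L\Phi(h)+\mathcal E(h),\qquad\|\mathcal E\|_{C^1(\mathcal Y)}\le m^Ce^{-L/4},
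\end{equation}
where the components of $\Phi$ are multiplied by $\ep$ and $\la$.

Indeed, each remaining error contains either an inner field restricted to $|y|\ge L$, or $\psi^\sharp$ restricted to $r\ge R/8$, where it is $O(m^Ce^{-cR})$. No derivative is lost. By Lemma \ref{system}, $q_2,q_3$ and $\bU_h$ are bounded by $m^C$ in the norm of $\mathcal X$, and $q_1$ is bounded with one power of $\br j$ less. The errors contain at most one derivative of $q_1$.

Let $\chi_0=\chi_{L/20}$ and $\mathcal A=(y+\ov U)\pa_x+L\chi_0|D_x|$. We define an outer operator $\cL$, in which the layer is damped. On the modes $l\ne0$,
\[
\cL\bR=(\mathcal A-\mu\Delta_\la)\bR+(1+\ov U')r_2e_1+\bU_h\cdot\na\bR+\bR\cdot\na\bU_h+\na_\la p .
\]
On the modes $l=0$, with $\Om=\pa_yr_1-\la^2\pa_xr_2/J$,
\begin{gather*}
\cL\bR=(\mathcal A-\mu\la^2\pa_x^2)\Om-\mu(J\Om)_{yy}+(\bU_h\cdot\na\Om)_{\ne}+(1-\chi_0)V_h\pa_y\Om_0,\\
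\mu J\Om_0=\int_{-1/(2\ka)}^y\ov{V_h\Om+r_2\Om_h}\,dy' .
\end{gather*}

\begin{lemma}\label{outer}
For large $m$, the operator $\cL:\mathcal X\to\mathcal Y$ is invertible and $\|\cL^{-1}\|\le m^C$.
\end{lemma}

\begin{proof}
The operator is a lower order perturbation of the Stokes operator, with coefficients bounded by $m^C$. By Stokes regularity, interpolation and the Fredholm alternative, it suffices to prove $\|\bR\|\le m^C\|F\|$ for $F=\cL\bR$. In this proof norms are $L^2$ norms. We write $\mathcal O$ for any quantity bounded by $m^C\|F\|+m^{-\infty}\|\bR\|$. By Stokes regularity, $\bR$ is bounded in $H^2$, and the pressure in $H^1$, by $m^C(\|F\|+\|\bR\|)$.

Let $\mathsf d=L+|y|$. Let $\varpi$ be a smooth weight comparable to $\br r^{-3}e^{-\al_1(r-R/2)_+/2}$, cut off near the wall. The errors from this cutoff are $\mathcal O$. Note that $|\na y|=r$ and $\br r^2\ls\mathsf d/L$.

Suppose that $k\ne0$ and $(\mathcal A-\mu\Delta_\la)g=g_1$. Test with $\varpi^2\mathsf d\,(1-i\sgn k\tanh(y/L))$ times the conjugate of $g$, smoothing $\mathsf d$ at $y=0$. The real part gives
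\begin{equation}\label{en}
|k|\|\varpi\mathsf d\,g\|+(|k|L)^{1/2}\|\varpi(\la k,\na_\perp)g\|\ls\|\varpi g_1\|+\mathcal O .
\end{equation}
The same holds for the equation of $\Om$, with the measure $Jdy$. We shall also use
\begin{equation}\label{wave}
\sum_k\br k^4\|\br r^9\bU_{h,k}\|_{W^{1,\infty}}\ls1,
\end{equation}
which follows from \eqref{sheet} and the exponential decay of $K_1$.

\emph{The modes $l\ne0$.} Write $\bR=(r_1,\bv)$, and give first components the weight $\rho$. Let $F'=F-\bU_h\cdot\na\bR-\bR\cdot\na\bU_h$. The pressure solves
\[
\Delta_\la p=\mathrm{div}F'-2\pa_x(1+\ov U')r_2-L\chi_0'|D_x|r_2 .
\]
Since $|\na_\perp p|\ge|l||p|/r$, the energy estimate gives
\[
\|\varpi(\la k,\na_\perp)p\|\ls\|\varpi\br rF'\|+\rho\|\varpi\br r^2\bv\|+\mathcal O .
\]
For $k\ne0$, apply \eqref{en} to the Cartesian components. The term $r_2e_1$ and the last pressure term are absorbed, because $\rho\br r^2\ls|k|\mathsf d/L$.

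Let $E_{\ne}$ be the norm of $\varpi(\pa_x,\na_\perp)\bR$ on the modes $k\ne0$. Let $E_0$ be the norm of $\br r^{-3}\na_\perp\bR$ on the modes $k=0$. By \eqref{wave},
\[
E_{\ne}\ls L^{-1/2}(E_{\ne}+E_0)+\mathcal O .
\]
For $k=0$, use the Stokes energy estimate for $\bv$, and then the scalar estimate for $r_1$ with weight $\br r^{-3}$. Only modes $k\ne0$ of $\bR$ enter $F'$, so $E_0\ls E_{\ne}+\mathcal O$. Hence $E_{\ne}+E_0=\mathcal O$.

\emph{The modes $l=0$.} The term $\bU_h\cdot\na\Om$ is absorbed in \eqref{en} by \eqref{wave}. The Dirichlet Green function is bounded by $\cG_k$, and $\|1/\mathsf d\|_{L^2(dy)}\ls1$. Therefore, on the $k$-th mode,
\[
\sup_{|y|\le2L}|r_2|\ls\la^{-1}\|\varpi\mathsf d\,\Om\|+\mathcal O .
\]
We have $\|\Om_h\|_{L^1_y}\ls\la$, and $\Om_h$ is $m^{-\infty}$ on the support of $1-\chi_0$. Also $|V_h|\ls J$ near the axis. Differentiating the formula for $\Om_0$, we get
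\[
\|\varpi(1-\chi_0)V_h\pa_y\Om_0\|\ls\|\varpi\Om\|+\ka^{1/2}\|\varpi\mathsf d\,\Om\|+\mathcal O .
\]
This is also absorbed, so $\|\varpi\Om\|=\mathcal O$. By the decay of $\cG_k$, the corresponding velocity is $\mathcal O$ on $r\le R/2$.

\emph{The wall region.} We have shown that $\|\bR\|_{L^2(r\le R/2)}=\mathcal O$, and that the modes $k=0$ are $\mathcal O$ in the whole pipe. Let $k\neq0$, and let $\chi_w$ vanish for $r\le R/4$ and equal $1$ for $r\ge R/2$. Test the momentum equation with $(1-i\sgn k)\chi_w^2$ times the conjugate of $\bR$, in the norm $\la^{-2}|r_1|^2+|\bv|^2$.

Transport gives the coefficient $|k|(y+\ov U)\gtrsim R^2/\ka$. It dominates the coefficient $R/\la$ of the term $r_2e_1$. Viscosity has the right sign, and there is no boundary term. The commutators and the pressure term are supported in $r\le R/2$. Thus $\|\bR\|^2\le\mathcal O\cdot(\|F\|+\|\bR\|)$, which proves the lemma.
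\end{proof}

We can now prove Proposition \ref{pipe}.

\begin{proof}
We look for $\bu_{\ne}=\bu_h+\bR$. The difference $D\mathcal F(\bu_h)-\cL$ consists of the terms with a factor $\chi_0$, and of terms containing $\bq$, $\Om_h$ or $\ov U'$. All of them are of lower order. Write this difference as $\mathcal K+\mathcal K'$, where $\mathcal K$ is obtained by multiplying it by $\chi_{L/5}$. Then $\|\mathcal K'\|_{\mathcal X\to\mathcal Y}=m^{-\infty}$.

The force $\mathcal K\bR$ is supported in $|y|\le2L/5$. By \eqref{mult} and the embedding $H^{n+1}(\mathbb R)\subset W^n$ for $\theta=0$, its inner norm is at most $m^Ce^{L/10}\|\bR\|_{\mathcal X}$.

Let $\mathcal Q$ collect the quadratic and cubic terms in $\bR$. By \eqref{resid} it suffices to solve
\[
\cL\bR=-\mathcal E(h)-\mathcal K'\bR-\mathcal Q(\bR),\qquad\Phi(h)+\mathcal K\bR=0,
\]
where the components of $\mathcal K\bR$ are divided by $\ep$ and $\la$. By Lemma \ref{outer} and the contraction principle, the first equation has a solution $\bR(h)$ with $\|\bR\|_{C^1(\mathcal X)}\le m^Ce^{-L/4}$. The second equation is then a perturbation of $\Phi(h)=0$ of size $m^{-\infty}$ in $C^1$.

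By Lemmas \ref{product} and \ref{inner}, the map $h\mapsto h-D\Phi(h^0)^{-1}(\Phi(h)+\mathcal K\bR(h))$ is a contraction near $h^0$. Its fixed point satisfies $h-h^0=o(1)$. For fixed $m$ both contractions are uniform and pointwise continuous in the parameters, so the solution is continuous in them.

The size of $\bu$ follows from the bounds in Lemma \ref{product}. Its modes $(1,0)$ and $(0,1)$ are nonzero by Proposition \ref{long}(i). The signs of $\sigma$ follow from Lemma \ref{inner} and Proposition \ref{long}(iii).
\end{proof}

\section{Appendix}
This appendix proves Lemma \ref{mode}. Its notation is local.

\subsection{Reduction to an ODE}
The operator $R_\pm$ maps $W^0$ to functions whose Fourier transform is bounded and of bounded variation. So $|\wh{\cT f}|\ls\br\eta^{-4}\|f\|_2$, and $\cT$ is compact on $W^{9/4}$, with range in $H^3$. It commutes with reflection. It is symmetric for the inner product $\int g(1-\pa_y^2)^3f$, because $R_\pm$ is its own transpose. So its nonzero eigenvalues are semisimple.

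Let $\sG,\sH,v$ be the averages over $\pm$. At $\ka=0$ we have $\sG_\pm=\sG\pm i\pi(f''+f)(0)\de_0$, and therefore
\begin{equation}\label{form}
(\cT f,f)_{H^3}=2B(f)-\|\sG\|_{H^{-1}}^2+\tfrac{\pi^2}2(f''+f)(0)^2 .
\end{equation}

Replace $\sG$ by $\sG+2\ka(f''+(a-1)f)$. To first order in $\ka$, the average of \eqref{streak} becomes
\begin{equation}\label{avg}
\begin{gathered}
y\sG=f''+f,\qquad y\sH=f'+v,\qquad\Delta_\ka v=\sG+2\ka\big(\sH+f''+(a-1)f\big),\\
(-\Delta_\ka)^3f=s(\sH''+\sH-\sG')+2\ka s\big(v''-\sH'+(a-1)v\big).
\end{gathered}
\end{equation}
Put $\eta=\tan\varphi$, $c=\cos2\varphi$, $d=\frac12\sin2\varphi$ and $e=\cos^2\varphi$. Write $\wh f=e^2\Phi$, $\wh\sG=-iX$ and $\wh\sH=Y$. A dot denotes $d/d\varphi$ on these functions. At $\ka=0$ we find
\begin{equation}\label{ode}
\dot X=c\Phi,\qquad\dot Y=X+d\Phi,\qquad\Phi=sw,\qquad w=cY-dX .
\end{equation}
The difference of the two copies $\pm$ solves the first two equations with $\Phi=0$. So the decay conditions are equivalent to
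\[
X(\tfrac\pi2)+X(-\tfrac\pi2)=0,\qquad Y(\tfrac\pi2)+Y(-\tfrac\pi2)=\pi X(\tfrac\pi2).
\]
For odd $f$ the boundary conditions are $Y(0)=0$ and $X(\frac\pi2)=0$. For even $f$ they are $X(0)=0$ and $Y(\frac\pi2)=\frac\pi2X(\frac\pi2)$. In each parity an eigenvalue is therefore simple. The solutions are entire in $\varphi$, so the eigenfunctions belong to $W^{9/4}$ with $\theta=\frac14$.

From \eqref{ode}, $\dot w=-4dY$. With $\vartheta=2\varphi$ and $\gamma=s/4$, this gives
\begin{equation}\label{w}
w_{\vartheta\vartheta}-2\cot\vartheta\,w_\vartheta+(\gamma\sin^2\vartheta-1)w=0 .
\end{equation}
Let $w_e$ be the even solution with $w_e(0)=1$, and let $w_o\sim\vartheta^3/3$ be the odd one. Their Wronskian is $\sin^2\vartheta$. Let $E,E',O$ be the values of $w_e,\pa_\vartheta w_e,w_o$ at $\vartheta=\pi/2$. By the symmetry $\vartheta\to\pi-\vartheta$,
\begin{equation}\label{conn}
w_e(\pi-\vartheta)=\sA w_e(\vartheta)+\sB w_o(\vartheta),\qquad w_o(\pi-\vartheta)=\sA'w_e(\vartheta)-\sA w_o(\vartheta),
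\end{equation}
where $\sA=1+2OE'$, $\sB=-2EE'$ and $\sA'\sB=1-\sA^2$. At $\varphi=\pi/2$, the value of $Y$ is minus the coefficient of $w_e$ in \eqref{conn}, and $X$ is $-2$ times the coefficient of $w_o$. Thus $1/s$ is an odd eigenvalue if and only if $\sA=0$. It is an even eigenvalue if and only if
\[
\Xi(\gamma):=\sA-\pi\sB=1+2E'(O+\pi E)=0 .
\]

\subsection{The first order correction}
Let $1/s$ be an even eigenvalue with $\sA\ne0$, and take $w=w_e$. Write the solution of \eqref{avg} as $(X,Y,\Phi)+i\ka(X_1,Y_1,\Phi_1)$. On the Fourier side, the $\ka$-derivative of $(-\Delta_\ka)^3$ is $-6i(\mathsf m\pa_\eta+\frac12\mathsf m')$, where $\mathsf m=(1+\eta^2)^2(1-\eta^2)$. We obtain
\[
\dot X_1=c\Phi_1,\qquad\dot Y_1=X_1+d\Phi_1+\Psi_2,\qquad\Phi_1=s(cY_1-dX_1)+\Psi_1,
\]
with
\begin{align*}
\Psi_1&=2s\big\{(ae^2-e)X-d(1+12ec)Y-3d(1+2c)w\big\},\\
\Psi_2&=2\big\{Y+s(a-2+2c)e^2w-d(1+2c)X\big\}.
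\end{align*}
Parity and decay require $Y_1(0)=0$ and $X_1(\frac\pi2)=0$. The solution is unique because $\sA\ne0$. It is
\[
X_1=\Theta X-Y+3sc^2ew+\beta X_o,\qquad Y_1=\Theta Y+ce(X+3sdw)+\beta Y_o,
\]
where $(X_o,Y_o)$ corresponds to $w_o$, $\beta=\gamma(a-\frac54)$, and
\[
\Theta=(1+2\beta)\varphi+2sd\Big(\frac{5a-7}{12}+\frac{4a-3}{16}c+\frac{a+4}{12}c^2+\frac{c^3}4\Big).
\]
To check the equations it suffices to verify two identities. First, the derivative of $Y^2+ce(X^2-3sw^2)$ along \eqref{ode} is $X\Psi_2-w\Psi_1$. Second,
\[
\dot\Theta=1+s\{(2a-3+2c)ce^2-d^2(1+c)(1+6c)\}
\]
is half the trace of the map $(X,Y)\mapsto(c\Psi_1,d\Psi_1+\Psi_2)$. The condition at $\pi/2$ follows from $X_o(\frac\pi2)=2\sA$ and $X(\frac\pi2)=-2\sA/\pi$.

With integrals over $0<\varphi<\pi/2$, put
\[
m_n=\int c^nw,\qquad m_\varphi=\int\varphi dw,\qquad n_0=\int dw_o,\qquad I(a)=s^{-1}\int d\,\Phi_1,
\]
where $d$ is the function $\frac12\sin2\varphi$ and the measure is $d\varphi$. Then
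\[
f_*(0)=s(m_0+m_1),\qquad(f_*''+f_*)(0)=2sm_1,\qquad\dot f'(0)=-2sI .
\]
The definition of $\mathsf h$ gives $\cD=\dot f'(0)(f_*''+f_*)(0)-f_*(0)(f_*''+2f_*)(0)$, that is,
\begin{equation}\label{D}
s^{-2}\cD(a)=-4m_1I(a)-(m_0+m_1)(m_0+3m_1).
\end{equation}
In $I$ we integrate the terms with $X$ and $Y$ by parts, using $\dot X=scw$ and $\dot w=-4dY$. We then remove $m_4$ and $m_5$ by the identities
\[
\gamma(m_0-2m_2+m_4)=5m_0-9m_2,\qquad\gamma(m_1-2m_3+m_5)=12m_1-16m_3 .
\]
They follow by testing \eqref{w} with $\sin^2\vartheta$ and $\sin^2\vartheta\cos\vartheta$. The result is
\begin{equation}\label{I}
\begin{split}
I(a)={}&m_\varphi+\gamma(a-\tfrac54)(2m_\varphi+n_0)-m_0-\tfrac74m_1\\
&+\gamma\Big(\frac{5a-4}6m_0+\frac{16a-11}{24}m_1-\frac{a+1}6m_2-\frac38m_3\Big).
\end{split}
\end{equation}

\subsection{Enclosures}
In the variable $\xi=1-\cos\vartheta\in[0,1]$, the solutions are series $\sum\mathsf c_n\xi^n$. The index runs over $\mathbb N_0$ for $w_e$, and over $\frac32+\mathbb N_0$ for $w_o$. The coefficients satisfy
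\[
(n+1)(2n-1)\mathsf c_{n+1}=(n-1)^2\mathsf c_n-\gamma(2\mathsf c_{n-1}-\mathsf c_{n-2}).
\]
For $\gamma\le7.3$, a bound $|\mathsf c_n|\le C\,0.6^n$ at three consecutive indices $n\ge9$ propagates to all larger $n$. This controls the tails. Summing twenty terms gives, with errors below $2\cdot10^{-4}$,
\[
\begin{array}{c|ccc}
\gamma&E&E'&O\\\hline
7.270&-2.3298&0.0703&0.2962\\
7.272&-2.3298&0.0723&0.2960
\end{array}
\]
Hence $\Xi(7.270)>0>\Xi(7.272)$. We fix a zero $\gamma$ in between, and put $s=4\gamma$.

For $\gamma=7.27$ the series are
\begin{align*}
w_e&\approx1-\xi-7.27\xi^2+1.6156\xi^3+5.2449\xi^4-0.8325\xi^5-1.4414\xi^6+0.1844\xi^7\\
&\qquad+0.2072\xi^8-0.0223\xi^9-0.0182\xi^{10}+0.0017\xi^{11}+0.0011\xi^{12},\\
w_o&\approx\tfrac{2\sqrt2}3\xi^{3/2}\big(1+0.05\xi-1.0305\xi^2+0.0038\xi^3+0.3499\xi^4-0.0071\xi^5\\
&\qquad\qquad\qquad-0.0586\xi^6+0.0014\xi^7+0.0058\xi^8\big),
\end{align*}
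with errors below $8\cdot10^{-4}$. In particular $|w_e|\le2.35$ and $|w_o|\le0.35$ for $0\le\vartheta\le\pi/2$. The kernel in the variation of constants formula with respect to $\gamma$ is $w_o(\vartheta)w_e(\vartheta')-w_e(\vartheta)w_o(\vartheta')$, which is at most $1.645$ in modulus. So at our value of $\gamma$, these expressions approximate $w_e$ and $w_o$ within $0.013$ and $0.003$.

At a zero of $\Xi$ we have $\sA=\pi E/(O+\pi E)$, $\sB=\sA/\pi$ and $\sA'=\pi(\sA^{-1}-\sA)$. Thus $\sA=1.0422\pm0.0008$ and $\sA'=-0.260\pm0.005$. By \eqref{conn}, both functions are known within $0.02$ on all of $[0,\pi]$. Integrating the approximations gives
\begin{gather*}
m_0=-0.366\pm0.033,\qquad m_2=0.462\pm0.017,\qquad m_3=-0.015\pm0.015,\\
m_\varphi=-0.292\pm0.009,\qquad n_0=0.048\pm0.011 .
\end{gather*}
Also $m_1=X(\frac\pi2)/s=-\sA/(2\pi\gamma)=-0.0228\pm0.0001$.

By \eqref{I}, $I(\frac12)>2.6$ and $I(1)<-0.3$. Moreover $0<(m_0+m_1)(m_0+3m_1)<0.2$, and $-4m_1\cdot2.6>0.23$. So \eqref{D} gives $\cD(1)<0<\cD(\frac12)$, which is (iii).

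Next, $\|f_*\|_{H^3}^2=4\pi s^2\int w^2$. By \eqref{form} and the Cauchy--Schwarz inequality,
\[
2B(f_*)\ge4\pi s\Big(\int w^2-\frac\pi2sm_1^2\Big)\ge4\pi s\Big(\frac2\pi m_0^2-0.024\Big)>0 .
\]
This is (ii). Since $\sA\ne0$, the number $1/s$ is not an odd eigenvalue, so it is simple.

\subsection{Absence of resonances}
For $l\ge2$, the number $\gamma/l^2$ lies in $(0,0.21]\cup[0.28,1.82]$. We show that $\sA$ and $\Xi$ do not vanish on this set. From here on $\gamma\le1.82$.

For $\gamma=0$ the solutions are $\cos\vartheta$ and $o(\vartheta)=\sin\vartheta-\vartheta\cos\vartheta$. On $[0,\pi/2]$, each of $w_e,w_o$ equals $\sum(-\gamma)^nw^{(n)}$, where
\[
w^{(n+1)}(\vartheta)=\int_0^\vartheta\big(o(\vartheta)\cos\vartheta'-o(\vartheta')\cos\vartheta\big)w^{(n)}(\vartheta')d\vartheta' .
\]
The kernel is nonnegative. Except for $\cos\vartheta$ itself, each $w^{(n)}$ vanishes at $0$, and $\pa_\vartheta w^{(n)}/\sin^2\vartheta$ is nonnegative and increasing. So it is convex in $\xi$, and $w^{(n)}\le\xi\,w^{(n)}(\frac\pi2)$. It follows that
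\[
w^{(n+1)}(\tfrac\pi2)\le0.215\,w^{(n)}(\tfrac\pi2),\qquad\pa_\vartheta w^{(n+1)}(\tfrac\pi2)\le0.634\,w^{(n)}(\tfrac\pi2).
\]
The first terms are explicit, and we obtain
\begin{gather*}
1-0.134\gamma\le O\le1,\qquad1-2.602\gamma\le O+\pi E\le1-2.467\gamma+0.531\gamma^2,\\
1+1.366\gamma-0.6\gamma^2\le-E'\le1+1.367\gamma+0.13\gamma^3 .
\end{gather*}
Thus $-OE'>\frac12$, so that $\sA<0$. The product $-E'(O+\pi E)$ exceeds $0.57$ for $\gamma\le0.21$, and it is below $0.49$ for $0.28\le\gamma\le1.82$. Hence $\Xi\ne0$ on both intervals. This proves (i), and completes the proof of Lemma \ref{mode}. \qed

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).
\bibitem{BGM} J. Bedrossian, P. Germain, N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, Ann. of Math. 185 (2017).
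\bibitem{CWZ1} Q. Chen, D. Wei, Z. Zhang, Linear stability of pipe Poiseuille flow at high Reynolds number regime, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CWZ2} Q. Chen, D. Wei, Z. Zhang, Transition threshold for the 3D Couette flow in a finite channel, Mem. Amer. Math. Soc. 296 (2024); arXiv:2006.00721.
\bibitem{Cr} A. D. D. Craik, Wave-induced longitudinal-vortex instability in shear flows, J. Fluid Mech. 125 (1982).
\bibitem{DPMW} J. D\'avila, M. del Pino, M. Musso, J. Wei, Gluing methods for vortex dynamics in Euler flows, Arch. Ration. Mech. Anal. 235 (2020).
\bibitem{De} K. Deguchi, Self-sustained states at Kolmogorov microscale, J. Fluid Mech. 781 (2015).
\bibitem{FE} H. Faisst, B. Eckhardt, Traveling waves in pipe flow, Phys. Rev. Lett. 91 (2003).
\bibitem{Gi} A. E. Gill, A mechanism for instability of plane Couette flow and of Poiseuille flow in a tube, J. Fluid Mech. 21 (1965).
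\bibitem{HS} P. Hall, F. T. Smith, On strongly nonlinear vortex/wave interactions in boundary-layer transition, J. Fluid Mech. 227 (1991).
\bibitem{LK} J. Lerner, E. Knobloch, The long-wave instability of a defect in a uniform parallel shear, J. Fluid Mech. 189 (1988).
\bibitem{LMZ} H. Li, N. Masmoudi, W. Zhao, A dynamical approach to the study of instability near Couette flow, Comm. Pure Appl. Math. 77 (2024).
\bibitem{MZ} N. Masmoudi, W. Zhao, Enhanced dissipation for the 2D Couette flow in critical space, Comm. Partial Differential Equations 45 (2020).
\bibitem{Na} M. Nagata, Three-dimensional finite-amplitude solutions in plane Couette flow: bifurcation from infinity, J. Fluid Mech. 217 (1990).
\bibitem{OTHO} O. Ozcakir, S. Tanveer, P. Hall, E. A. Overman, Travelling wave states in pipe flow, J. Fluid Mech. 791 (2016).
\bibitem{PW} W. R. C. Phillips, Z. Wu, On the instability of wave-catalysed longitudinal vortices in strong shear, J. Fluid Mech. 272 (1994).
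\bibitem{Re} O. Reynolds, An experimental investigation of the circumstances which determine whether the motion of water shall be direct or sinuous, and of the law of resistance in parallel channels, Phil. Trans. R. Soc. 174 (1883).
\bibitem{SWX} K. Sha, Y. Wang, C. Xie, Rigidity of Hagen--Poiseuille flows in a straight pipe, arXiv:2612.01767.
\bibitem{SB} F. T. Smith, R. J. Bodonyi, Amplitude-dependent neutral modes in the Hagen--Poiseuille flow through a circular pipe, Proc. R. Soc. Lond. A 384 (1982).
\bibitem{Wa} F. Waleffe, On a self-sustaining process in shear flows, Phys. Fluids 9 (1997).
\bibitem{WK} H. Wedin, R. R. Kerswell, Exact coherent structures in pipe flow: travelling wave solutions, J. Fluid Mech. 508 (2004).
\bibitem{WZ} D. Wei, Z. Zhang, Transition threshold for the 3D Couette flow in Sobolev space, Comm. Pure Appl. Math. 74 (2021).
\end{thebibliography}
\end{document}
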